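# Small-time null controllability is equivalent to fixed-time stabilization by continuous stationary feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a linear control system on a reflexive Banach space. We prove that it is null controllable in every time with bounded controls if and only if, for every $T>0$, some continuous time-independent feedback makes the origin stable and brings every initial state to rest by time $T$. This solves the stationary finite-time stabilization problem for the heat equation, in any dimension and with internal or boundary control. We also obtain sharp settling times, and finite-time stabilization of all Leray–Hopf solutions of the three-dimensional Navier–Stokes equations.

## 1. Introduction

Let $X\ne\{0\}$ be a real reflexive Banach space and $U$ a real Banach space. Let $A$ generate a $C_0$-semigroup $S$ on $X$, and let $B\in\mathcal L(U,X)$. We consider mild solutions of
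$$y'=Ay+Bu,\qquad y(0)=y_0. \tag{1}$$
Call $F:X\to U$ a *regular feedback* if it is continuous, vanishes at $0$, and is locally Lipschitz on $X\setminus\{0\}$. The *settling time* $\mathcal T(y_0)$ is the first time after which the solution with $u=F(y)$ vanishes.

Does null controllability give a regular feedback with finite settling time? In finite dimension the answer is yes [2, 11]. For the heat equation with localized or boundary control the question has, to my knowledge, remained open even in dimension one. I recall it being raised by Coron in lectures on [4].

### Previous results

- **Time-varying feedback.** Coron and Nguyen [4] stabilized the one-dimensional heat equation in small time. Xiang treated internal control in any dimension [22] and, locally, the two-dimensional Navier–Stokes equations [21]. These laws are periodic in time and are designed for a prescribed ball of initial data. Later results for KdV [16], for self-adjoint and skew-adjoint systems [8], and for Allen–Cahn [24] also use a clock.
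- **Switched feedback.** Polyakov, Coron and Rosier [18] reached zero in finite time for the one-dimensional heat equation by state-dependent switching between backstepping gains; see also [5, 9]. These controls are discontinuous.
- **Stationary finite-time feedback.** Results in Hilbert spaces rely on extra structure, such as exact controllability [12], homogeneity [19], or a control acting on the whole state [14].
- **Stationary linear feedback.** Xiang, Xiao and Zhang [23] showed that quantitative observability is equivalent to quantitative rapid stabilization for a class of parabolic systems. They also treated two-dimensional steady flows. The decay there is exponential.

### New results

**Theorem 1.** *The following are equivalent.*

1. *For every $T>0$, every $y_0\in X$ can be steered to $0$ in time $T$ by a control in $L^\infty(0,T;U)$.*
2. *For every $T>0$ there is a regular feedback $F$ such that $y'=Ay+BF(y)$ has a unique solution on $[0,\infty)$ for each $y_0\in X$, the origin is Lyapunov stable, and $\mathcal T(y_0)\le T$ for all $y_0\in X$.*

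*If $X$ is a separable Hilbert space, $F$ can be taken $C^\infty$ on $X\setminus\{0\}$.*

No assumption is made on the spectrum of $A$ or on the control cost. The cost determines the settling time, as follows.

Let $\kappa(\delta)$ be the infimum of the constants $C$ such that every $y_0$ can be steered to $0$ in time $\delta$ with $\|u\|_{L^\infty},\|y\|_{L^\infty}\le C\|y_0\|$. Then $\kappa\ge1$ and $\kappa$ is nonincreasing. Under condition 1 it is finite, by the open mapping theorem. For $m>0$ consider the condition
$$\kappa(\delta)\le \exp(c\,\delta^{-m})\quad\text{for some $c>0$ and all }0<\delta\le1. \tag{C$_m$}$$

**Theorem 2.** *Let $m>0$ and $0<\theta<1$.*

*(a) If $(\mathrm C_m)$ holds, the feedback of Theorem 1 can be chosen so that, for small $y_0$,*
$$\sup_{t\ge0}\big(\|y(t)\|+\|F(y(t))\|\big)\le3\|y_0\|^\theta,\qquad \mathcal T(y_0)\le C\Big(\log\frac1{\|y_0\|}\Big)^{-1/m}. \tag{2}$$
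*Conversely, the existence of a regular feedback satisfying (2) implies $(\mathrm C_m)$.*

*(b) Let $\mathcal N:X\times U\to X$ be locally Lipschitz, with $\|\mathcal N(y,u)\|\le C(\|y\|+\|u\|)^\gamma$ near $0$ and $\gamma\theta>1$. With the feedback constructed in (a), the equation $y'=Ay+BF(y)+\mathcal N(y,F(y))$ has a unique global solution for small $y_0$, and (2) holds.*

In the applications, $\Omega\subset\mathbb R^d$ is a smooth bounded connected domain. The sets $\omega\subset\Omega$ and $\Gamma\subset\partial\Omega$ are nonempty and open, and $|\cdot|$ is the $L^2(\Omega)$ norm.

**Theorem 3 (heat equation).** *Let $q\in L^\infty(\Omega)$, $T>0$ and $0<\theta<1$. Consider either*
$$y_t=\Delta y+qy+1_\omega u,\quad y|_{\partial\Omega}=0,\qquad U=L^2(\omega),$$
*or*
$$y_t=\Delta y+qy,\quad y|_{\partial\Omega}=1_\Gamma u,\qquad U=L^2(\Gamma).$$
*There is a regular feedback $F:L^2(\Omega)\to U$, smooth away from $0$, such that every $y_0\in L^2(\Omega)$ has a unique solution in $C([0,\infty);L^2(\Omega))$, and this solution vanishes for $t\ge T$. For small $y_0$,*
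$$|y(t)|+\|u(t)\|\le C|y_0|^\theta,\qquad \mathcal T(y_0)\le \frac{C}{\log(1/|y_0|)}.$$

For $d\in\{2,3\}$, consider the Navier–Stokes system
$$y_t-\Delta y+(y\cdot\nabla)y+\nabla\pi=g(x)+1_\omega u,\qquad \operatorname{div}y=0,\qquad y|_{\partial\Omega}=0. \tag{3}$$
Let $H\subset L^2(\Omega)^d$ and $V\subset H^1_0(\Omega)^d$ be the usual solenoidal spaces. A *Leray–Hopf solution* is a weak solution in $C_w([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);V)$ that satisfies the energy inequality from time $0$ and from almost every later time.

**Theorem 4 (Navier–Stokes).** *Let $y_e\in C^\infty(\overline\Omega)^d$ be a steady solution of (3) with $u=0$, and let $\eta>0$. Put $m=1$ if $y_e=0$, and $m=4$ otherwise. There is a regular feedback $\mathcal F:H\to L^2(\omega)^d$ with $\|\mathcal F\|\le\eta$ such that (3) with $u=\mathcal F(y-y_e)$ has Leray–Hopf solutions for every $y_0\in H$. All of them satisfy the following.*

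*(a) If $|y_0-y_e|$ is small, then $|y(t)-y_e|\le C|y_0-y_e|^{1/2}$ for all $t$, and $y(t)=y_e$ for $t\ge C(\log(1/|y_0-y_e|))^{-1/m}$.*

*(b) If $y_e=0$, then for every $y_0\in H$ we have $y(t)=0$ for $t\ge C\log(2+|y_0|)$.*

I know of no earlier finite-time stabilization theorem, even with time-varying feedback, for the boundary-controlled heat equation with $d\ge2$ or for three-dimensional weak solutions of (3).

Controllability in *some* time is not enough, even if no bound on the settling time is required.

**Proposition 5.** *Suppose that $S$ is a group, and that some regular feedback brings every point of a nonempty open set to $0$ in finite time. Then condition 1 of Theorem 1 holds.*

By finite speed of propagation, the wave equation controlled on $\omega$ therefore has no such feedback if $\Omega\setminus\overline\omega\neq\emptyset$. This is so even under the geometric control condition.

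### The idea

Nguyen [16], building on [10, 20], uses the Gramian
$$\langle Q_\lambda\xi,\xi\rangle=\int_0^\infty e^{-2\lambda s}\|B^*S(-s)^*\xi\|^2\,ds .$$
His method has three ingredients: a Lyapunov identity for $Q_\lambda$, a lower bound on $Q_\lambda$ from the cost of fast controls, and a control $-B^*\xi$ given by the costate $\xi=Q_\lambda^{-1}y$. He then lets $\lambda\to\infty$ on a time schedule.

We keep the three ingredients, but replace the quadratic form by a family of norms $G_\tau$ on $X^*$ that makes sense for irreversible systems. The state selects the parameter $\tau$, as in Korobov's controllability function [11]. Steering along a normal to a convex set goes back to Krasovskii and Subbotin [13], and the partition of unity argument to Artstein [1]. The resulting feedback is not given by a closed formula.

## 2. Gramian norms

In Sections 2 and 3 we assume condition 1 of Theorem 1, except when proving the converse. Since $X$ is reflexive, $S(t)^*$ is a $C_0$-semigroup on $X^*$.

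A norm $N$ has the *Kadec property* if $\xi_n\rightharpoonup\xi$ and $N(\xi_n)\to N(\xi)$ imply $\xi_n\to\xi$. The next lemma imitates Kadec's renorming of spaces with a basis.

**Lemma 6.** *There are $\omega_0\ge0$ and an equivalent strictly convex norm $N\le\|\cdot\|$ on $X^*$, with the Kadec property, such that $N(S(t)^*\xi)\le e^{\omega_0t}N(\xi)$ for $t\ge0$.*

*Proof.* By Troyanski's theorem [25], a reflexive space has an equivalent locally uniformly convex norm. Let $\|\cdot\|_0$ be such a norm on $X^*$. It is strictly convex and has the Kadec property.

Choose $\omega_0\ge0$ so that $W(t)=e^{-\omega_0t}S(t)^*$ decays exponentially. Set $P(\xi)=\sup_{t\ge0}\|W(t)\xi\|_0$ and
$$N(\xi)^2=P(\xi)^2+\int_0^\infty\|W(t)\xi\|_0^2\,dt+\sum_{k\ge1}2^{-k}P\big(\xi-W(1/k)\xi\big)^2 .$$
This is an equivalent norm, and no term increases when $\xi$ is replaced by $W(s)\xi$. The integral is a strictly convex function of $\xi$, because $\xi_1\ne\xi_2$ implies $W(t)\xi_1\ne W(t)\xi_2$ for small $t$. Hence $N$ is a strictly convex norm.

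Suppose $\xi_n\rightharpoonup\xi$ and $N(\xi_n)\to N(\xi)$. Each term of $N^2$ is weakly lower semicontinuous, and so is the sum of the other terms. Each term therefore converges to its value at $\xi$.

Put $\phi_n(t)=\|W(t)\xi_n\|_0^2$ and $\phi(t)=\|W(t)\xi\|_0^2$. Since $\liminf\phi_n\ge\phi$, dominated convergence gives $\int(\phi-\phi_n)^+\to0$. As $\int\phi_n\to\int\phi$, we get $\phi_n\to\phi$ in $L^1$, and almost everywhere along a subsequence.

Along this subsequence, the Kadec property of $\|\cdot\|_0$ gives $W(t)\xi_n\to W(t)\xi$ for almost every $t$. By the semigroup law this holds for every $t>0$. Thus, for each $k$,
$$\limsup_n P(\xi_n-\xi)\le 2P\big(\xi-W(1/k)\xi\big).$$
The right side tends to $0$ as $k\to\infty$. The argument applies to every subsequence, so $\xi_n\to\xi$. Finally, multiply $N$ by a small constant. ∎

Fix $a>0$. A *weight* is a continuous nondecreasing function $\rho$ on $(-\infty,a)$ that vanishes on $(-\infty,0]$, is positive and $C^1$ on $(0,a)$, and satisfies
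$$\rho(a-2\delta)\ge\kappa(\delta)/\delta\quad\text{for small }\delta>0. \tag{4}$$
Weights exist because $\kappa$ is finite and monotone. Condition (4) constrains $\rho$ only near $a$. For $0\le\tau<a$, define
$$r(\tau)=\sup_{\delta>0}\frac{\rho(\tau-\delta)}{\kappa(\delta)},\qquad J(\tau)=\int_0^\tau r,\qquad R(\tau)=\int_0^\tau\rho .$$
The function $r$ is nondecreasing, and $0<r\le\rho$ on $(0,a)$. It is continuous, since $\kappa\ge1$ makes the functions under the supremum locally equicontinuous. By (4), $r(a-\delta)\ge1/\delta$ for small $\delta$. Hence $J:[0,a)\to[0,\infty)$ is a homeomorphism.

For $\tau<a$, let $K_\tau$ be the set of initial states of trajectories of (1) such that
$$\|y(t)\|\le\rho(\tau-t)\ \text{ for all }t\ge0,\qquad \|u(t)\|\le\rho(\tau-t)\ \text{ for a.e. }t\ge0.$$
These sets are symmetric and increase with $\tau$, and $K_\tau=\{0\}$ for $\tau\le0$. Define the seminorms
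$$k_\tau(\xi)=\sup_{x\in K_\tau}\langle\xi,x\rangle .$$
If $S$ is a group and the state constraint is relaxed to $y(\tau)=0$, this supremum is $\int_0^\tau\rho(\tau-s)\|B^*S(-s)^*\xi\|\,ds$. So $k_\tau$ is an $L^1$ version of the Gramian.

A state of norm less than $\rho(\tau-\delta)/\kappa(\delta)$ lies in $K_\tau$: steer it to zero in time $\delta$, then switch off the control. Therefore
$$r(\tau)\|\xi\|\le k_\tau(\xi)\le\rho(\tau)\|\xi\|\qquad(0\le\tau<a). \tag{5}$$
If $(y,u)$ is a trajectory as in the definition of $K_\sigma$, then $y(h)\in K_{\sigma-h}$. Pairing Duhamel's formula with $\xi$ and taking the supremum gives
$$k_\sigma(S(h)^*\xi)\le k_{\sigma-h}(\xi)+\rho(\sigma)\int_0^h\|B^*S(s)^*\xi\|\,ds. \tag{6}$$

Let $\alpha(\tau)=\frac14\int_0^\tau e^{-\omega_0s}r(\tau-s)\,ds$. This function is nondecreasing, is positive on $(0,a)$, and satisfies $\alpha'+\omega_0\alpha=r/4$. The *Gramian norms* are
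$$G_\tau(\xi)=\int_0^\tau k_\sigma(\xi)\,d\sigma+\alpha(\tau)N(\xi),\qquad 0<\tau<a,$$
and we set $G_0=0$.

**Lemma 7.** *For $0\le\sigma\le\tau<a$,*
$$\big(J(\tau)-J(\sigma)\big)\|\xi\|\le G_\tau(\xi)-G_\sigma(\xi)\le2\big(R(\tau)-R(\sigma)\big)\|\xi\|. \tag{7}$$
*For fixed $\tau\in(0,a)$ and $\xi\in X^*$, as $h\downarrow0$,*
$$G_{\tau+h}(S(h)^*\xi)\le G_\tau(\xi)+h\Big(R(\tau)\|B^*\xi\|+\tfrac14r(\tau)\|\xi\|\Big)+o(h). \tag{8}$$

*Proof.* Inequality (7) follows from (5) and $0\le\alpha'\le\rho/4$. Integrating (6) over $0<\sigma<\tau+h$ gives
$$\int_0^{\tau+h}k_\sigma(S(h)^*\xi)\,d\sigma\le\int_0^\tau k_\sigma(\xi)\,d\sigma+R(\tau+h)\int_0^h\|B^*S(s)^*\xi\|\,ds.$$
By Lemma 6,
$$\alpha(\tau+h)N(S(h)^*\xi)\le\alpha(\tau+h)e^{\omega_0h}N(\xi)=\big(\alpha(\tau)+\tfrac h4r(\tau)+o(h)\big)N(\xi).$$
Adding the two inequalities gives (8). ∎

Inequality (8) takes the place of the Lyapunov identity.

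## 3. The feedback

Define
$$\Theta(y)=\min\{\tau\in[0,a):\ \langle\xi,y\rangle\le G_\tau(\xi)\text{ for all }\xi\in X^*\}.$$
By (7) and $J(a^-)=\infty$, the minimum exists, and
$$|J(\Theta(y))-J(\Theta(z))|\le\|y-z\|,\qquad J(\Theta(y))\le\|y\|\le2R(\Theta(y)). \tag{9}$$
In particular, $\Theta$ is continuous and vanishes only at $0$.

**Lemma 8 (costate).** *For $y\ne0$ there is a unique unit vector $\xi(y)\in X^*$ with*
$$\langle\xi(y),y\rangle=G_{\Theta(y)}(\xi(y)).$$
*The map $y\mapsto\xi(y)$ is norm continuous on $X\setminus\{0\}$.*

*Proof.* Let $\tau=\Theta(y)$. The functional $\langle\cdot,y\rangle$ attains its maximum $\ell\le1$ on the weakly compact set $\{G_\tau\le1\}$. If $\ell<1$, then (7) gives $\langle\cdot,y\rangle\le\ell G_\tau\le G_\sigma$ for some $\sigma<\tau$, contradicting the definition of $\Theta$. So $\ell=1$.

The norm $G_\tau$ is strictly convex, since it is the sum of a seminorm and a strictly convex norm. The maximizer $\zeta(y)$ is therefore unique. Set $\xi(y)=\zeta(y)/\|\zeta(y)\|$.

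Let $y_n\to y$ and $\zeta_n=\zeta(y_n)$. By (7) and the continuity of $\Theta$, the sequence $\zeta_n$ is bounded and $G_\tau(\zeta_n)\to1$. Every weak limit point $\zeta$ satisfies $\langle\zeta,y\rangle=1$ and $G_\tau(\zeta)\le1$. Hence $\zeta_n\rightharpoonup\zeta(y)$ and $G_\tau(\zeta_n)\to G_\tau(\zeta(y))$.

Both summands of $G_\tau$ are weakly lower semicontinuous, so $N(\zeta_n)\to N(\zeta(y))$. The Kadec property gives $\zeta_n\to\zeta(y)$. ∎

For $y\ne0$, consider the following conditions on $v\in U$:
$$\|v\|<R(\Theta(y)),\qquad R(\Theta(y))\|B^*\xi(y)\|+\langle B^*\xi(y),v\rangle<\tfrac18r(\Theta(y)). \tag{10}$$
They can be satisfied, by the definition of the dual norm, and they are convex in $v$. By Lemma 8, a vector that satisfies them at $y$ also satisfies them near $y$.

Glue these locally constant choices with a locally finite, locally Lipschitz partition of unity on $X\setminus\{0\}$. This gives a locally Lipschitz map $F$ such that $v=F(y)$ satisfies (10) for every $y\neq0$. In a separable Hilbert space, use a smooth partition of unity.

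Set $F(0)=0$. Since $\|F(y)\|\le R(\Theta(y))$, the map $F$ is a regular feedback.

**Lemma 9 (descent).** *Let $t>0$ and $f\in L^1(0,t;X)$. Let $y$ be a mild solution of $y'=Ay+BF(y)+f$ on $[0,t]$. Suppose that $\tau=\Theta(y(t))>0$ and*
$$\limsup_{h\downarrow0}\frac1h\int_{t-h}^t\|f\|\le\frac{r(\tau)}8 .$$
*Then $\Theta(y(t-h))>\tau+h/2$ for all small $h>0$.*

*Proof.* Write $\xi=\xi(y(t))$ and $\xi_h=S(h)^*\xi$. Suppose that $\Theta(y(t-h))\le\tau+h/2$ along a sequence $h\downarrow0$. By (7), (8) and $\|\xi_h\|\to1$,
$$\begin{aligned}\langle\xi_h,y(t-h)\rangle&\le G_{\tau+h/2}(\xi_h)\le G_{\tau+h}(\xi_h)-\tfrac h2r(\tau)\|\xi_h\|\\&\le G_\tau(\xi)+h\big(R(\tau)\|B^*\xi\|-\tfrac14r(\tau)\big)+o(h).\end{aligned}$$
Duhamel's formula on $[t-h,t]$ gives
$$G_\tau(\xi)=\langle\xi,y(t)\rangle\le\langle\xi_h,y(t-h)\rangle+h\langle B^*\xi,F(y(t))\rangle+\tfrac h8r(\tau)+o(h).$$
Combine the two inequalities, divide by $h$, and pass to the limit:
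$$\tfrac18r(\tau)\le R(\tau)\|B^*\xi\|+\langle B^*\xi,F(y(t))\rangle .$$
This contradicts (10). ∎

**Proof of Theorem 1.** Assume condition 1 and take $a=T/2$. Let $y$ be any closed-loop solution, and let $\Theta(y_0)<\tau_0<a$.

By Lemma 9, there is no first time $t<2\tau_0$ at which $\Theta(y(t))=\tau_0-t/2$. So, as long as the solution exists, $\Theta(y(t))<\tau_0-t/2$ for $t<2\tau_0$, and $y(2\tau_0)=0$.

If $y_0=0$, every $\tau_0\in(0,a)$ is allowed. Hence a solution that reaches $0$ stays there. In general, letting $\tau_0\downarrow\Theta(y_0)$ and using (9) and (10), we obtain
$$\Theta(y(t))\le\big(\Theta(y_0)-t/2\big)^+,\qquad \|y(t)\|+\|F(y(t))\|\le3R(\Theta(y_0)). \tag{11}$$

For $y_0\ne0$, local Lipschitz continuity gives a unique maximal solution with values in $X\setminus\{0\}$, defined on an interval $[0,t^*)$. By (11), $t^*\le2\Theta(y_0)$ and the control is bounded. Duhamel's formula then shows that $y$ has a limit at $t^*$. By maximality this limit is $0$, and extension by zero gives the unique global solution.

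Stability follows from (9) and (11), and $\mathcal T(y_0)\le2\Theta(y_0)<T$. This proves condition 2.

Conversely, under condition 2 the function $t\mapsto F(y(t))$ is a continuous null control on $[0,T]$. ∎

**Remark.** The same first-contact argument shows robustness to disturbances. If $\tau_*\in(0,a)$ and $\|f\|_{L^\infty}\le r(\tau_*)/8$, every solution of $y'=Ay+BF(y)+f$ satisfies $\Theta(y(t))\le\max\{\tau_*,\Theta(y_0)-t/2\}$.

## 4. Settling time and nonlinear perturbations

**Lemma 10.** *Assume $(\mathrm C_m)$ and let $p>1$. If $\Lambda$ is large and $\rho(\tau)=\exp(-\Lambda\tau^{-m})$ for small $\tau>0$, then $r\ge J\ge\rho^p$ near $0$.*

*Proof.* Choose $s\in(0,\frac12)$ with $(1-2s)^{-m}<p$. For small $\tau$,
$$J(\tau)\ge s\tau\,r((1-s)\tau)\ge s\tau\,\frac{\rho((1-2s)\tau)}{\kappa(s\tau)}\ge s\tau\exp\Big(-\big[\Lambda(1-2s)^{-m}+cs^{-m}\big]\tau^{-m}\Big).$$
The bracket is less than $p\Lambda$ when $\Lambda$ is large. Also $J(\tau)\le\tau r(\tau)\le r(\tau)$ for $\tau\le1$. ∎

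**Proof of Theorem 2.** (a) Use Lemma 10 with $p=1/\theta$. Let $y_0\ne0$ be small and $\tau=\Theta(y_0)$. By (9), $\rho(\tau)^p\le J(\tau)\le\|y_0\|$. Hence
$$R(\tau)\le\rho(\tau)\le\|y_0\|^\theta,\qquad \tau^m\le\frac{p\Lambda}{\log(1/\|y_0\|)}.$$
Now (11) gives (2).

Conversely, assume (2) and let $\delta$ be small. States of norm $\exp(-(C/\delta)^m)$ reach zero by time $\delta$, with state and control bounded by $1$. By linearity of (1), $\kappa(\delta)\le\exp((C/\delta)^m)$. Monotonicity of $\kappa$ covers the remaining $\delta\le1$.

(b) Since $\gamma>p$, there is $\tau_*>0$ such that $\Theta(y)\le\tau_*$ implies
$$\|\mathcal N(y,F(y))\|\le C\big(3\rho(\Theta(y))\big)^\gamma\le r(\Theta(y))/8 .$$
Thus Lemma 9 applies in this region with $f=\mathcal N(y,F(y))$, and $f$ is bounded there. The proof of Theorem 1, restricted to $\tau_0\le\tau_*$, gives existence, uniqueness and (11) whenever $\Theta(y_0)<\tau_*$. Then (2) follows as in (a). ∎

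Published cost estimates usually concern $L^2$ controls. The next lemma converts them by a variant of the telescoping argument of Phung and Wang [17].

**Lemma 11.** *Let $H$, $X$ and $U$ be Hilbert spaces, with $H\subset X$ continuously and $\|S(t)\|_{\mathcal L(X,H)}\le Ct^{-n}$ for $0<t\le1$. Suppose that each $x\in H$ can be steered to zero in any time $\delta\le1$ with $\|u\|_{L^2}\le\exp(c\delta^{-m})\|x\|_H$. Then $(\mathrm C_m)$ holds in $X$.*

*Proof.* Using no control during the first half of the time interval gives the same $L^2$ bound for $x\in X$, with a larger $c$. By duality and the boundedness of $B$, for $0<\ell\le1$,
$$\|S(\ell)^*\xi\|^2\le e^{2c\ell^{-m}}\int_0^\ell\|B^*S(t)^*\xi\|^2dt\le Ce^{2c\ell^{-m}}\|\xi\|\int_0^\ell\|B^*S(t)^*\xi\|\,dt.$$
Put $I=\int_0^\delta\|B^*S(t)^*\xi\|\,dt$ and $x_k=\|S(\delta/(k+1))^*\xi\|$. Apply the inequality to $S(\delta/(k+1))^*\xi$ with $\ell=\delta/(k(k+1))$. For $k\ge1$ this gives
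$$x_{k-1}\le(c_kIx_k)^{1/2},\qquad c_k=C\exp\big(2c\,k^m(k+1)^m\delta^{-m}\big).$$
The sequence $x_k$ is bounded, so iteration yields
$$\|S(\delta)^*\xi\|\le I\prod_{k\ge1}c_k^{2^{-k}}\le\exp(c'\delta^{-m})\,I.$$
For $x\in X$, the functional $B^*S(\delta-\cdot)^*\xi\mapsto-\langle S(\delta)^*\xi,x\rangle$ is therefore well defined and bounded on a subspace of $L^1(0,\delta;U)$. By Hahn–Banach it is represented by some $u$ with $\|u\|_{L^\infty}\le\exp(c'\delta^{-m})\|x\|$. This $u$ steers $x$ to zero, and Duhamel's formula bounds the state. ∎

## 5. The heat equation

**Proof of Theorem 3.** Let $H=L^2(\Omega)$ and $A=\Delta+q$, with domain $H^2\cap H^1_0$. Let $X=D(A)'$. The semigroup extends to $X$, and $\|S(t)\|_{\mathcal L(X,H)}\le C/t$ for $t\le1$.

In both cases $B\in\mathcal L(U,X)$. For boundary control, $B^*\varphi=-\partial_\nu\varphi|_\Gamma$, and this trace is bounded on $H^{7/4}(\Omega)$. So in both cases
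$$\|S(t)B\|_{\mathcal L(U,H)}\le Ct^{-7/8}\qquad(0<t\le T). \tag{12}$$

With internal control, every $y_0\in H$ can be steered to zero in time $\delta\le1$ with $\|u\|_{L^2}\le e^{c/\delta}|y_0|$ [7].

The boundary case follows by the usual extension argument. Enlarge $\Omega$ across $\Gamma$, extend $y_0$ and $q$ by zero, and control from a ball in the added region. The controlled solution has norm at most $e^{c/\delta}|y_0|$ in $L^2(0,\delta;H^1)$. Its trace on $\Gamma$ is a null control with a bound of the same form.

Lemma 11 now gives $(\mathrm C_1)$ in $X$. Take the feedback of Theorem 2 and restrict it to $H$. By (12), solutions starting in $H$ are continuous in $H$ and satisfy
$$|y(t)|\le C(|y_0|+\|u\|_{L^\infty})\qquad(0\le t\le T).$$
The conclusions follow from Theorem 1, (2) and $\|y_0\|_X\le C|y_0|$. ∎

The order of the settling time is sharp. Consider internal control with $q=0$ and $\Omega\setminus\overline\omega\ne\emptyset$. The cost is then at least $e^{c/\delta}$ for some $c>0$ and all small $\delta$ [15]. The converse argument in Theorem 2(a) rules out $\mathcal T(y_0)=o(1/\log(1/|y_0|))$ for any stabilizing regular feedback.

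## 6. The Navier–Stokes equations

We build the feedback in a space so weak that the nonlinearity is bounded by the kinetic energy. The energy inequality then recovers the $L^2$ norm.

### The linear system

Let $\mathbb P$ be the Leray projector and $\lambda_1$ the first Stokes eigenvalue. The Oseen operator
$$Az=\mathbb P\big(\Delta z-(y_e\cdot\nabla)z-(z\cdot\nabla)y_e\big),\qquad D(A)=H^2\cap V,$$
generates an analytic semigroup on $H$. Put $\nu=\|\nabla y_e\|_\infty$ and $L=\nu-A$, so that $\langle Lz,z\rangle\ge|\nabla z|^2$. Let $X$ be the completion of $H$ for the norm
$$\|z\|=\lambda_1^2|L^{-2}z|\le|z| .$$
Then $\|S(t)\|_{\mathcal L(X,H)}\le Ct^{-2}$ for $t\le1$. The space $X$ is dual to $D(A^{*2})$, and Stokes regularity gives $D(A^{*2})\subset H^4\subset C^1(\overline\Omega)$. Hence
$$\|\mathbb P\operatorname{div}(z\otimes z)\|\le C|z|^2. \tag{13}$$

We also need the interpolation inequality
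$$\mu|z|^2\le|\nabla z|^2+C\mu^5\|z\|^2\qquad(z\in V,\ \mu\ge1). \tag{14}$$
To prove it, let $P_\mu=\mu(\mu+L)^{-1}$, which is a contraction on $H$. The function $\psi=z-P_\mu z$ solves $(\mu+L)\psi=Lz$ in $V'$. Testing with $\psi$ gives $|\psi|\le C\mu^{-1/2}|\nabla z|$. Since $z=(I+P_\mu)\psi+P_\mu^2z$ and $\|L(\mu+L)^{-1}\|_{\mathcal L(H)}\le2$, we get
$$|z|\le C\mu^{-1/2}|\nabla z|+C\mu^2\|z\|.$$
Replacing $\mu$ by a large multiple of itself proves (14).

Put $\beta=\lambda_1/8$ and $Bv=\beta\,\mathbb P(1_\omega v)$. The Oseen system is null controllable from $\omega$ in any time $\delta\le1$, with $L^2$ cost at most $\exp(c\delta^{-m})$. For $m=4$ this is the bound given by the Carleman estimate of [6], as recalled in [23]. For $y_e=0$ and $m=1$ it is the theorem of [3]. By Lemma 11, $(\mathrm C_m)$ holds in $X$.

### The closed loop

Take a weight as in Lemma 10 with $p=3/2$, and let $F$ be the corresponding feedback. Fix $\tau_1\in(0,a)$ and put $M=R(\tau_1)$. Let $\widetilde F$ be $F$ followed by the projection onto the closed ball of radius $M$. Then $\widetilde F=F$ on $\{\Theta\le\tau_1\}$. For small $\varepsilon>0$, define
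$$\mathcal F(x)=\varepsilon\beta\,\widetilde F(x/\varepsilon).$$
This is a regular feedback on $H$, bounded by $\varepsilon\beta M\le\eta$.

The usual Galerkin construction gives Leray–Hopf solutions. Indeed, the approximations converge strongly in $L^2_{\rm loc}([0,\infty);H)$, so the bounded continuous feedback term passes to the limit.

Let $y$ be any Leray–Hopf solution and put $z=(y-y_e)/\varepsilon$. Testing with elements of $D(A^{*3})$ shows that $z$ is a weak, hence mild, solution in $X$ of
$$z'=Az+B\widetilde F(z)+f,\qquad f=-\varepsilon\,\mathbb P\operatorname{div}(z\otimes z).$$
Set
$$E=|z|^2,\qquad D=2|\nabla z|^2+2\langle(z\cdot\nabla)y_e,z\rangle-2\beta\langle1_\omega\widetilde F(z),z\rangle .$$
Combine the energy inequality for $y$, the weak formulation tested with $y_e$, and the steady equation. This gives
$$E(t)+\int_s^tD\le E(s)\qquad(t\ge s) \tag{15}$$
for $s=0$ and for almost every $s>0$. Call such a time $s$ *good*. A solution restarted at a good time is again a Leray–Hopf solution.

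Let $w\in C^1([0,t])$ be positive and nondecreasing. Integrate (15) against $w'(s)\,ds$ and add $w(0)$ times the case $s=0$. We obtain
$$w(t)E(t)\le w(0)E(0)+\int_0^t(w'E-wD). \tag{16}$$
By (14), with $C$ independent of $\varepsilon$,
$$\mu E-D\le C\big(\mu^5\|z\|^2+\|\widetilde F(z)\|^2\big)\qquad(\mu\ge1). \tag{17}$$

**Lemma 12.** *For each $C_0\ge1$ there are $C_1,\varepsilon_0>0$ with the following property. Let $\varepsilon\le\varepsilon_0$ and $0<\tau_0\le\tau_1$. If $\Theta(z(0))<\tau_0$ and $E(0)\le C_0\rho(\tau_0)^{3/2}$, then*
$$E(t)\le C_1\rho(\tau_0-t/2)^{3/2}\quad\text{for all }t\ge0 .$$
*In particular, $z(t)=0$ for $t\ge2\tau_0$.*

*Proof.* Put $b(t)=\tau_0-t/2$. Suppose that $\Theta(z)\le b$ on $[0,t_1]$, where $t_1<2\tau_0$. On this interval $\widetilde F(z)=F(z)$, and
$$\|z\|+\|F(z)\|\le3R(b)\le3a\rho(b).$$
Apply (16) and (17) with $w=\rho(b)^{-3/2}$ and $\mu=1+w'/w$. For $t\le t_1$,
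$$w(t)E(t)\le C_0+C\int_0^{\tau_1}\Big(1+\frac{\rho'}{\rho}\Big)^5\rho^{1/2}\,d\tau=:C_1 .$$
The integral is finite because $\rho(\tau)=\exp(-\Lambda\tau^{-m})$ near $0$. The constant $C_1$ does not depend on $\varepsilon$, $\tau_0$ or $t_1$.

By Lemma 10, $r/\rho^{3/2}$ has a positive lower bound on $(0,\tau_1]$. So (13) gives, for a suitable $\varepsilon_0$,
$$\|f\|\le C\varepsilon C_1\rho(b)^{3/2}\le r(b)/8\quad\text{on }[0,t_1].$$
Lemma 9 now shows that $t_1$ cannot be the first time at which $\Theta(z)=b$. Hence $\Theta(z)<b$ and $E\le C_1\rho(b)^{3/2}$ on $[0,2\tau_0)$. By continuity in $X$, $z(2\tau_0)=0$.

Letting $s\uparrow2\tau_0$ through good times in (15) shows that $2\tau_0$ is good. The solution restarted there has zero initial data, so what we have proved applies to it with every $\tau_0\in(0,\tau_1]$. It therefore vanishes on $[0,2\tau_1]$ and, by iteration, forever. ∎

**Proof of Theorem 4.** (a) The case $z(0)=0$ is covered by Lemma 12. For small $z(0)\ne0$, define $\tau_0$ by $\rho(\tau_0)^{3/2}=2|z(0)|$. By (9) and Lemma 10,
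$$J(\Theta(z(0)))\le|z(0)|<\rho(\tau_0)^{3/2}\le J(\tau_0).$$
So Lemma 12 applies. It gives $|z(t)|^2\le2C_1|z(0)|$, and $z$ vanishes after the time
$$2\tau_0\le C\big(\log(1/|z(0)|)\big)^{-1/m}.$$
Since $\varepsilon$ is fixed, this proves (a).

(b) When $y_e=0$, we have $\|S(t)\|_{\mathcal L(X)}\le e^{-\lambda_1t}$. Waiting long enough before applying a null control shows that $\kappa(\delta_0)=1$ for some $\delta_0\ge1$. In the construction above, choose
$$a=5\delta_0,\qquad\tau_1=4\delta_0,\qquad\rho=1\text{ on }[\delta_0,4\delta_0],\qquad C_0=\delta_0^2 .$$
These choices are compatible with the conditions on $\rho$ near $0$ and near $a$.

Then $r\ge1$ on $[2\delta_0,3\delta_0]$, so $J(3\delta_0)\ge\delta_0$. Also $M\le4\delta_0$, and $D\ge\lambda_1E-\beta^2M^2/\lambda_1$. Taking $w=e^{\lambda_1t}$ in (16) gives
$$E(t)\le e^{-\lambda_1t}E(0)+\delta_0^2/4 .$$
Hence there is a good time $s\le C\log(2+|y_0|)$ with
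$$E(s)\le\delta_0^2=C_0\rho(\tau_1)^{3/2}.$$
By (9), $\Theta(z(s))\le3\delta_0<\tau_1$. Lemma 12 gives $z(t)=0$ for $t\ge s+2\tau_1$. ∎

## 7. Proof of Proposition 5

Fix $\delta>0$. Let $Z$ be the set of states that can be steered to zero in time $\delta$ by bounded controls. It is the range of the bounded operator
$$L^\infty(0,\delta;U)\to X,\qquad u\mapsto-\int_0^\delta S(-s)Bu(s)\,ds .$$
By the open mapping theorem, either $Z=X$ or $Z$ is meagre.

Since $S$ is a group, the closed-loop equation defines a local flow $\Phi_t$ on $X\setminus\{0\}$ in both time directions. Each $\Phi_t$ is a homeomorphism between open subsets of $X$.

If the solution from $y_0\neq0$ first reaches zero at a time in $(k\delta,(k+1)\delta]$, then $\Phi_{k\delta}(y_0)\in Z$. So $\bigcup_{k\ge0}\Phi_{k\delta}^{-1}(Z)$ contains a nonempty open set. By Baire's theorem, $Z$ is not meagre. Hence $Z=X$. ∎
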